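\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\loss}{\mathcal{L}}
\newcommand{\trunc}{\mathcal{T}}
\newcommand{\PL}{\mathsf{L}}
\newcommand{\PR}{\mathsf{R}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\epsilon}

\title{Convergence of the density matrix renormalization group\\ below the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
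We study the two-site density matrix renormalization group (DMRG), which computes the ground state of a quantum spin chain by alternating minimization over the nonconvex set of matrix product states. Consider a nearest-neighbor chain of $n$ sites with a unique ground state and a constant spectral gap. We prove that the algorithm in its usual form, started at any matrix product state whose energy is a fixed margin below the first excited level, reaches energy error $\eps$ in $O(n^2\log(1/\eps))$ sweeps, with a bond dimension polynomial in $n$ and $1/\eps$. The energy threshold cannot be raised. When the gap is only inverse polynomial, we show that a safeguarded version is still efficient, provided that the ground state has good approximations of polynomial bond dimension. Our approach adapts the analysis of alternating minimization over nonconvex sets by Ha and Barber, and requires no lower bound on the small Schmidt coefficients. As an application, DMRG follows any gapped path of Hamiltonians from a product ground state in polynomial time.
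\end{abstract}

\section{Introduction}\label{sec:intro}

Computing the ground state of a quantum many-body system is an eigenvalue problem whose dimension is exponential in the number of particles. For one-dimensional systems, the standard approach is to impose a low-rank structure on the eigenvector, and to optimize over one small piece of that structure at a time. This is White's density matrix renormalization group \cite{white92,white93}; see \cite{schollwock} for a review.

Its success is only partly understood. The area law \cite{hastings07} explains why the ground state of a gapped chain has the required structure, and there are polynomial-time algorithms that find it \cite{lvv,alvv}. Those algorithms are quite different from DMRG, which has remained a heuristic. To our knowledge, it has been open whether DMRG converges in polynomial time on gapped chains, even when it is started at a state of very low energy.

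To state the problem, let $n,q\ge2$, and let
\[
H=\sum_{j=1}^{n-1}h_j,\qquad 0\preceq h_j\preceq I,
\]
act on $(\C^q)^{\otimes n}$, where $h_j$ involves only the sites $j$ and $j+1$. For a given \emph{bond dimension} $D$, we wish to solve
\[
\text{minimize }\inner{\psi}{H\psi}\text{ over unit vectors $\psi$ with Schmidt rank at most $D$ across every cut.}
\]
Such vectors are called matrix product states (MPS). DMRG sweeps back and forth along the chain, and at each pair of neighboring sites it performs the steps
\[
\begin{cases}
\text{Freeze all other sites, and minimize the energy over the two free sites;}\\
\text{Truncate the result to rank $D$ by a singular value decomposition.}
\end{cases}
\]
The second step can increase the energy. We therefore also study a \emph{safeguarded} version, which accepts an update only if it passes a descent test, and otherwise takes a truncated gradient step.

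We prove polynomial guarantees for both methods under three conditions:
\begin{itemize}
\item Loss function: The ground state is unique, with a spectral gap of at least $\Delta$. This serves as our restricted strong convexity condition.
\item Nonconvex constraints: The ground state is close to rank $r$ across each cut, and $D$ exceeds $r$ by a polynomial factor. For a constant gap, the area law supplies a suitable $r$.
\item Initialization: The starting energy is below the first excited level. This condition cannot be relaxed to any higher energy threshold.
\end{itemize}
The result for unmodified DMRG is Theorem~\ref{thm:dmrg}. The result for the safeguarded version, which is polynomial in $1/\Delta$ as well, is Theorem~\ref{thm:safe}. Neither applies to an arbitrary starting point, from which the algorithm can fail. In Section~\ref{sec:examples} we show how continuation along a gapped path provides the initialization.

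\subsection{Related work}\label{sec:related}

\paragraph{Algorithms and hardness for spin chains}
Landau, Vazirani and Vidick \cite{lvv} gave the first polynomial-time algorithm for gapped chains, and Arad et al.\ \cite{alvv} gave a faster one. Neither needs an initial guess. Earlier, Hastings \cite{hastings09} showed that a path of chains with constant gap can be followed in classical polynomial time. For a constant gap, our contribution is therefore a guarantee for DMRG itself, and not a new complexity classification. In the negative direction, Eisert \cite{eisert} showed that certain multi-site variational problems in DMRG are NP-hard. Schuch, Cirac and Verstraete \cite{scv} showed that finding a unique MPS ground state is as hard as factoring when the gap is inverse polynomial.

\paragraph{Alternating methods in tensor formats}
In numerical analysis, DMRG appears as the modified alternating linear scheme \cite{hrs}. The closest convergence results that we know are the following two. Rohwedder and Uschmajew \cite{ru} prove local linear convergence of the one-site scheme, near a nondegenerate minimizer that has exactly the prescribed ranks. They do not give polynomial bounds on the neighborhood or on the rate. Dolgov and Savostyanov \cite{ds} prove global convergence for positive definite linear systems, for a variant that enlarges the ranks using the residual. Here the bond dimension is fixed throughout, and all bounds are explicit. We use the known fact that, for nearest-neighbor $H$, the vector $H\psi$ lies in the sum of the two-site subspaces at $\psi$ \cite{haegeman,hubig}. Lemma~\ref{lem:sweep} extends it to the moving subspaces of a sweep.

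\paragraph{Nonconvex constraints}
Our plan of proof comes from Ha and Barber \cite{hb}, who build on \cite{bh}. They relax the first-order optimality condition for each block by a term measuring the concavity of the constraint set, combine the relaxed conditions, and absorb the extra terms into restricted strong convexity. Inexact steps are then handled through a tolerance. To make the concavity small, we compare with a target of lower rank, an idea from iterative hard thresholding \cite{jtk,lb} that is also close to the trimming argument of \cite{lvv}. Our descent test is of the kind used in proximal alternating methods \cite{abrs}.

\paragraph{Entanglement spectra}
To control the truncation in unmodified DMRG, we prove a Poincar\'e inequality for the Schmidt coefficients of each intermediate state. Related bounds on the spread of the entanglement spectrum of a gapped ground state are due to Anshu, Harrow and Soleimanifar \cite{ahs}. Kim, Kuwahara and collaborators \cite{kk} bound Schmidt tails under time evolution, and obtain error guarantees for the time-dependent version of DMRG. The passage from a Poincar\'e inequality to a tail bound goes back to Gromov and Milman \cite{gm}.

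\section{Optimization over matrix product states}\label{sec:mps}

Let $E_0$ be the smallest eigenvalue of $H$, and write $A=H-E_0I$, so that $0\preceq A\preceq nI$. The loss of a unit vector is its excess energy,
\[
\loss(\psi)=\inner{\psi}{A\psi}.
\]
The algorithms use only differences of energies, so they do not need to know $E_0$.

\emph{Cut $j$} separates the sites $1,\dots,j$ from the sites $j+1,\dots,n$. Relative to this cut a vector is a matrix, whose singular values $\sigma_1\ge\sigma_2\ge\cdots$ are its Schmidt coefficients. We write $\rank_j$ for the rank of this matrix, and $\trunc^j_D$ for its truncation to the $D$ largest singular values, with ties broken arbitrarily. The norm $\norm{\cdot}$ of a vector is always Euclidean.

\subsection{Sweeps}\label{sec:sweeps}

We describe the algorithm in terms of subspaces. A left-to-right sweep starts from a unit vector $\psi_0$, together with subspaces $R_j$ of the state space of the sites $j,\dots,n$, such that
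\[
R_{n+1}=\C,\qquad R_j\subset\C^q\otimes R_{j+1},\quad \dim R_j\le D\quad(2\le j\le n),\qquad \psi_0\in\C^q\otimes R_2 .
\]
For any MPS of bond dimension $D$, the spans of its right Schmidt vectors have these properties. Set $L_0=\C$. For $j=1,\dots,n-1$, form the \emph{two-site space}
\[
V_j=L_{j-1}\otimes\C^q\otimes\C^q\otimes R_{j+2},
\]
and perform the steps
\begin{equation}\label{eqn:sweep}
\begin{cases}
\text{Choose a unit vector $\psi_j\in V_j$ with $\rank_j(\psi_j)\le D$;}\\
\text{Choose $L_j\subset L_{j-1}\otimes\C^q$, with $\dim L_j\le D$, containing the left Schmidt vectors of $\psi_j$ at cut $j$.}
\end{cases}
\end{equation}
By induction,
\begin{equation}\label{eqn:invariant}
\psi_{j-1}\in L_{j-1}\otimes\C^q\otimes R_{j+1}\subset V_j ,
\end{equation}
so $\psi_{j-1}$ is itself a feasible choice at step $j$. The next sweep is the mirror image of this one: it starts from $\psi_{n-1}$ and the spaces $L_j$. By symmetry, it suffices to analyze left-to-right sweeps. We write $\psi^{(k)}$ for the state after $k$ sweeps.

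The methods that we consider differ only in the choice of $\psi_j$. Since $\dim V_j\le q^2D^2$, the compression of $H$ to $V_j$ can be formed in $\mathrm{poly}(n,q,D)$ operations by the usual contractions \cite{schollwock}. As is customary, we treat eigenvalue and singular value decompositions of matrices of this size as polynomial-time operations.

Let $\PL_j$ and $\PR_j$ be the orthogonal projections onto $L_j$ and $R_j$, each tensored with the identity on the remaining sites. Then $\PR_2\preceq\PR_3\preceq\cdots\preceq\PR_{n+1}=I$, and $P_j=\PL_{j-1}\PR_{j+2}$ is the projection onto $V_j$. Define the local gradient and the increment at step $j$ by
\[
G_j=P_j\big(A-\loss(\psi_{j-1})\big)\psi_{j-1},\qquad \delta_j=\psi_j-\psi_{j-1}.
\]
Although each $V_j$ is a tiny subspace, these quantities determine the full gradient at the start of the sweep.

\begin{lemma}\label{lem:sweep}{\bf (Sweep identity.)}
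For any sweep of the form \eqref{eqn:sweep},
\begin{equation}\label{eqn:identity}
\big(A-\loss(\psi_0)\big)\psi_0=G_1+\sum_{j=2}^{n-1}(I-\PR_{j+1})G_j-\sum_{j=1}^{n-1}(I-\PR_{j+2})A\delta_j .
\end{equation}
The vectors $G_1$ and $(I-\PR_{j+1})G_j$, for $2\le j\le n-1$, are mutually orthogonal.
\end{lemma}

All of the lemmas in Sections~\ref{sec:mps}--\ref{sec:inexact} are proved in Appendix~\ref{app:proofs}.

\subsection{Concavity of the rank constraint}\label{sec:concavity}

Under a rank constraint, $G_j$ need not be small even when no step makes progress. To measure the progress that is available, consider the truncated gradient step
\begin{equation}\label{eqn:grad}
z_j=\psi_{j-1}-\frac{G_j}{2n},\qquad \chi_j=\trunc^j_D(z_j)\in V_j,\qquad s_j=\norm{\chi_j-\psi_{j-1}} .
\end{equation}
In the framework of \cite{bh,hb}, first-order optimality fails by at most the local concavity coefficient, times the operator norm of the gradient, times a squared distance. For matrices of rank at most $D$, the coefficient with respect to the nuclear norm is $1/(2\sigma_D)$. If $s_j=0$, the operator norm of $G_j$ is at most $2n\sigma_D$. The product of the two is thus at most $n$, however small $\sigma_D$ may be. This is still too large to be absorbed by the gap. It becomes small when we test only against directions of much lower rank.

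\begin{lemma}\label{lem:firstorder}{\bf (Relaxed first-order optimality.)}
Let $1\le r\le D$ and $\gamma=\sqrt{r/(D+1-r)}$. Suppose that $\xi$ is within distance $\zeta$ of a vector with $\rank_j\le r$, and let $y$ be any vector with $\rank_j(y)\le r$. Then
\[
|\inner{\xi}{G_j}|\le 2n\norm{\xi}\big(s_j+\gamma\norm{z_j-y}\big)+\zeta\norm{G_j}.
\]
\end{lemma}

We will apply this with both $\norm{\xi}$ and $\norm{z_j-y}$ controlled by the distance to the ground state. The term containing $\gamma$ is then quadratic in that distance, and $\gamma$ plays the role of the concavity coefficient.

\section{Convergence analysis of safeguarded sweeps}\label{sec:safe}

We begin with sweeps in which every step decreases the energy.

\begin{definition}\label{def:safe}{\bf (Descent test.)}
Fix $0<\mu\le n/6$. A sweep is \emph{safeguarded} if each of its steps satisfies
\begin{equation}\label{eqn:test}
\loss(\psi_j)+\mu\norm{\delta_j}^2+\mu s_j^2\le\loss(\psi_{j-1}).
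\end{equation}
\end{definition}

\begin{lemma}\label{lem:test}
The choice $\psi_j=\chi_j/\norm{\chi_j}$ satisfies \eqref{eqn:test}. Consequently, so does any minimizer of $\loss(\psi)+\mu\norm{\psi-\psi_{j-1}}^2$ over the unit vectors $\psi\in V_j$ with $\rank_j(\psi)\le D$.
\end{lemma}

Thus the definition covers proximal alternating minimization over the nonconvex blocks, as well as alternating gradient descent. It also covers the method that tries the usual DMRG update first, and falls back on $\chi_j/\norm{\chi_j}$ when the test fails. Evaluating the test costs one additional singular value decomposition.

\subsection{Assumptions}\label{sec:assumptions}

\begin{assumption}\label{assump:gap}{\bf (Spectral gap.)}
The eigenvalue $E_0$ is simple, with unit eigenvector $\Omega$, and all other eigenvalues of $H$ are at least $E_0+\Delta$, where $0<\Delta\le1$.
\end{assumption}

Under this assumption $\Delta(I-\Omega\Omega^*)\preceq A$ and $\Delta A\preceq A^2\preceq nA$. Hence every unit vector $\psi$ satisfies
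\begin{equation}\label{eqn:basic}
1-|\inner{\Omega}{\psi}|^2\le\frac{\loss(\psi)}{\Delta},\qquad
\loss(\psi)\big(\Delta-\loss(\psi)\big)\le\norm{(A-\loss(\psi))\psi}^2\le n\loss(\psi).
\end{equation}
In particular, a small loss implies a small distance to $\Omega$, up to a phase.

\begin{assumption}\label{assump:rank}{\bf (Approximately low rank.)}
For an integer $r\ge1$ and some $\zeta\ge0$, we have $\norm{\Omega-\trunc^j_r(\Omega)}\le\zeta$ at every cut $j$.
\end{assumption}

The quantity $\zeta$ is the analogue of the statistical error in \cite{hb}. It can be taken to be zero when $\Omega$ is an MPS of bond dimension $r$.

\begin{assumption}\label{assump:init}{\bf (Initialization.)}
The initial state is an MPS of bond dimension at most $D$, and $\loss(\psi^{(0)})\le(1-\eta)\Delta$ for some $0<\eta\le1$.
\end{assumption}

\subsection{Convergence guarantee}\label{sec:guarantee}

\begin{theorem}\label{thm:safe}
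Suppose that Assumptions~\ref{assump:gap}, \ref{assump:rank} and \ref{assump:init} hold, and that
\[
D\ge\max\Big\{q,\ \frac{37\,n^3r}{\eta\Delta^2}\Big\}.
\]
Then any sequence of safeguarded sweeps satisfies, for all $k\ge0$,
\[
\loss(\psi^{(k)})\le\Big(1-\frac{\eta\Delta\mu}{40n^3}\Big)^k\loss(\psi^{(0)})+\frac{16n^3\zeta^2}{\eta}.
\]
\end{theorem}

The proof is given in Section~\ref{sec:proof_safe}. With $\mu=n/6$, the first term falls below $\eps$ after $O\big(\frac{n^2}{\eta\Delta}\log\frac1\eps\big)$ sweeps.

\subsubsection{Dependence on the Schmidt coefficients}

A local analysis on the manifold of fixed-rank tensors works in a neighborhood whose size shrinks with the smallest retained Schmidt coefficient. That is a serious restriction here, because $D$ is chosen precisely so that this coefficient is negligible. In Theorem~\ref{thm:safe}, the region of convergence and the rate do not involve the Schmidt coefficients at all, and the iterates are allowed to be rank deficient. The theorem also shows that, below the first excited level, any state at which the safeguarded sweeps stall is already close to the ground state.

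\section{Inexact alternating minimization}\label{sec:inexact}

We now remove the safeguard. Let $\varphi_j$ minimize $\loss$ over all unit vectors in $V_j$, without a rank constraint. It is a lowest eigenvector of the compression of $H$ to $V_j$. The usual DMRG update is
\begin{equation}\label{eqn:dmrg}
\psi_j=\frac{\trunc^j_D(\varphi_j)}{\norm{\trunc^j_D(\varphi_j)}} .
\end{equation}
We view $\psi_j$ as an inexact solution of the block problem, and first allow it to be any feasible vector close to $\varphi_j$. Call step $j$ \emph{regular} if $\loss(\psi_{j-1})\le(1-\eta/2)\Delta$.

\begin{theorem}\label{thm:inexact}
Suppose that Assumptions~\ref{assump:gap} and \ref{assump:init} hold, and let $0<\eps\le\eta\Delta/4$. Suppose that each regular step of each sweep satisfies
\begin{equation}\label{eqn:tol}
|\inner{\psi_j}{\varphi_j}|^2\ge1-\tau,\qquad\text{where}\quad\tau=\frac{\eta^2\Delta\eps}{72n^4}.
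\end{equation}
Then all steps are regular, and for all $k\ge0$,
\begin{equation}\label{eqn:rate}
\loss(\psi^{(k)})\le\Big(1-\frac{\eta^2\Delta}{36n^2}\Big)^k\loss(\psi^{(0)})+\eps .
\end{equation}
\end{theorem}

The proof is given in Section~\ref{sec:proof_inexact}.

\subsection{The usual DMRG update}\label{sec:dmrg}

For the update \eqref{eqn:dmrg}, the quantity $1-|\inner{\psi_j}{\varphi_j}|^2=\sum_{a>D}\sigma_a(\varphi_j)^2$ is the \emph{discarded weight}, which implementations routinely monitor. It remains to show that a polynomial bond dimension keeps it below $\tau$.

The area law does not answer this question. It concerns $\Omega$, whereas $\varphi_j$ may be at a constant distance from $\Omega$. Nor can we apply it to the compression of $H$ to $V_j$. That operator describes a chain of four sites whose end sites have dimension up to $D$, and gapped chains of this kind can have entanglement of order $\log D$ \cite{ahlnsv}. Our argument uses both operators. The overlap with $\Omega$ forces $\varphi_j$ to have some large Schmidt coefficients, and the gap of the compression then forces the remaining ones to decay.

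\begin{lemma}\label{lem:tail}{\bf (Discarded weight.)}
Suppose that Assumptions~\ref{assump:gap} and \ref{assump:rank} hold with $\zeta\le\sqrt\eta/10$. Then, at any regular step, the Schmidt coefficients of $\varphi_j$ at cut $j$ satisfy
\[
\sum_{a>D}\sigma_a(\varphi_j)^2\le4\Big(\frac{100\,r}{\eta D}\Big)^{\theta},\qquad\text{where}\quad\theta=\frac\eta8\sqrt{\frac\Delta q}.
\]
\end{lemma}

The lemma needs only a constant-accuracy approximation to $\Omega$, which the area law provides. We use it in the following form \cite{hastings07,aklv}: under Assumption~\ref{assump:gap}, the entropy $\sum_a\sigma_a(\Omega)^2\log\sigma_a(\Omega)^{-2}$ at every cut is at most a constant $S(q,\Delta)$ that does not depend on $n$. Combining these results gives our main theorem.

\begin{theorem}\label{thm:dmrg}
Suppose that Assumptions~\ref{assump:gap} and \ref{assump:init} hold, and let $0<\eps\le\eta\Delta/4$. Let $r$ be such that Assumption~\ref{assump:rank} holds with $\zeta=\sqrt\eta/10$; the value $r=\lceil\exp(100\,S(q,\Delta)/\eta)\rceil$ always qualifies. If
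\begin{equation}\label{eqn:D}
D\ge\frac{100\,r}{\eta}\Big(\frac{288\,n^4}{\eta^2\Delta\eps}\Big)^{1/\theta},
\end{equation}
then unmodified two-site DMRG, given by \eqref{eqn:sweep} and \eqref{eqn:dmrg}, satisfies \eqref{eqn:rate} for all $k\ge0$.

In particular, for fixed $q$, $\Delta$ and $\eta$, it reaches energy error $2\eps$ in $O(n^2\log(1/\eps))$ sweeps, with a bond dimension and a running time polynomial in $n$ and $1/\eps$.
\end{theorem}

The local eigenvector does not have to be exact. If $\norm{\widetilde\varphi-\varphi_j}\le t$, then the optimality of truncation gives
\[
\norm{\trunc^j_D(\widetilde\varphi)-\varphi_j}\le2t+\norm{\trunc^j_D(\varphi_j)-\varphi_j}.
\]
So \eqref{eqn:tol} still holds when $t\le\sqrt\tau/4$ and $D$ exceeds the bound \eqref{eqn:D} by a factor $4^{1/\theta}$.

\section{Examples}\label{sec:examples}

This section gives a setting in which the initialization comes for free, and then shows that the initialization condition is sharp. The proofs are in Appendix~\ref{app:examples}.

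\subsection{Continuation along a gapped path}

Let $H(t)=\sum_jh_j(t)$, for $t\in[0,1]$, be a family of chains as in Section~\ref{sec:intro}, with $\norm{h_j(t)-h_j(t')}\le\Lambda|t-t'|$ for some $\Lambda>0$. Suppose that each $H(t)$ satisfies Assumption~\ref{assump:gap} with the same $\Delta$, and that the ground state of $H(0)$ is a known product state. Set $N=\lceil8n\Lambda/\Delta\rceil$. Starting from this product state, we run sweeps on $H(1/N),H(2/N),\dots,H(1)$ in turn, and initialize each stage at the output of the previous one.

\begin{corollary}\label{cor:path}
Let $0<\eps\le\Delta/8$ and $\eta=1/2$. Consider either of the following methods:
\begin{itemize}
\item[(a)] unmodified DMRG, with $r=\lceil\exp(200\,S(q,\Delta))\rceil$ and with $D$ satisfying \eqref{eqn:D};
\item[(b)] safeguarded sweeps, with $\mu=n/6$ and $D\ge\max\{q,74n^3r/\Delta^2\}$, where every $H(t)$ satisfies Assumption~\ref{assump:rank} with $\zeta^2\le\eps/(32n^3)$.
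\end{itemize}
Run $\lceil960n^2/\Delta\rceil$ sweeps at each stage, and then $\lceil480n^2\Delta^{-1}\log(1/\eps)\rceil$ further sweeps on $H(1)$. The output has energy within $2\eps$ of the ground energy of $H(1)$.
\end{corollary}

Part (a) runs in polynomial time when $q$, $\Delta$ and $\Lambda$ are fixed. Part (b) is polynomial in all of $n$, $q$, $r$, $\Lambda$, $1/\Delta$ and $\log(1/\eps)$. It therefore allows the gap to shrink polynomially along the path, as long as the ground states have approximations of polynomial rank.

\subsection{Sharpness of the initialization condition}

Let $q=2$, $n\ge3$ and $0<\Delta<1$, and consider the Ising chain with a boundary term,
\begin{equation}\label{eqn:ising}
h_j=|01\rangle\langle01|+|10\rangle\langle10|\quad(j\ge2),\qquad
h_1=|01\rangle\langle01|+|10\rangle\langle10|+\Delta\,|11\rangle\langle11| .
\end{equation}

\begin{lemma}\label{lem:ising}
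The chain \eqref{eqn:ising} has a unique product ground state, and its gap is exactly $\Delta$. The product state $|1\cdots1\rangle$ has loss $\Delta$. If $L_j$ and $R_j$ are taken to be the spans of the Schmidt vectors, then this state is left unchanged, up to a phase, by unmodified and by safeguarded sweeps, for every $D$.
\end{lemma}

Hence Assumption~\ref{assump:init} cannot be weakened to $\loss(\psi^{(0)})\le\Delta$, no matter how large the bond dimension is. Metastable states of this kind are well known. The point of the example is that one occurs exactly at the threshold of our theorems.

\section{Proofs of theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:safe}}\label{sec:proof_safe}

By \eqref{eqn:test} the loss never increases, so each sweep starts from a state $\psi_0$ with $e=\loss(\psi_0)\le(1-\eta)\Delta$. Fix one sweep, and let $W=\loss(\psi_0)-\loss(\psi_{n-1})$. We will prove that
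\begin{equation}\label{eqn:goal}
W\ge\frac{\eta\Delta\mu}{40n^3}\Big(e-\frac{16n^3\zeta^2}{\eta}\Big).
\end{equation}
The theorem follows by iterating this bound. It is trivial for $e=0$, so assume $e>0$, and set $X=\sqrt{e/\Delta}$.

First we collect the consequences of our assumptions. Summing \eqref{eqn:test} gives
\begin{equation}\label{eqn:sumtest}
\sum_js_j^2+\sum_j\norm{\delta_j}^2\le W/\mu .
\end{equation}
By \eqref{eqn:basic} and monotonicity of the loss, for every $j$,
\begin{equation}\label{eqn:small}
\norm{\psi_{j-1}-\inner{\Omega}{\psi_{j-1}}\Omega}\le X,\qquad \norm{G_j}\le\sqrt{ne}=\sqrt{n\Delta}\,X .
\end{equation}
Let $\Omega^\perp$ be the component of $\Omega$ orthogonal to $\psi_0$, so that $\norm{\Omega^\perp}\le X$. Since $\PR_j\psi_0=\psi_0$ for all $j\ge2$,
\begin{equation}\label{eqn:Rsmall}
\norm{(I-\PR_j)\Omega}=\norm{(I-\PR_j)\Omega^\perp}\le X .
\end{equation}
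Finally, the lower bound on $D$ gives $D-r\ge36n^3r/(\eta\Delta^2)$, and hence
\begin{equation}\label{eqn:gamma}
\gamma\le\frac{\sqrt\eta\,\Delta}{6n^{3/2}} .
\end{equation}

Now take the inner product of the sweep identity \eqref{eqn:identity} with $\Omega$. Since $A\Omega=0$, the left side has absolute value $e\,|\inner{\Omega}{\psi_0}|$, which is at least $\sqrt\eta\,\Delta X^2$ by \eqref{eqn:basic}. We bound the three parts of the right side in turn.

\paragraph{The first step.} The rank across cut $1$ is at most $q\le D$, so $\chi_1=z_1$ and $\norm{G_1}=2ns_1$. Also $G_1$ is orthogonal to $\psi_0$. Therefore
\[
|\inner{\Omega}{G_1}|=|\inner{\Omega^\perp}{G_1}|\le2nXs_1 .
\]

\paragraph{The other local gradients.} For $j\ge2$, define $\xi_j=\PL_{j-1}(\PR_{j+2}-\PR_{j+1})\Omega$. As $G_j=P_jG_j$, we have $\inner{\Omega}{(I-\PR_{j+1})G_j}=\inner{\xi_j}{G_j}$. The projections $\PR_{j+2}-\PR_{j+1}$ are mutually orthogonal and sum to $I-\PR_3$, so by \eqref{eqn:Rsmall},
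\[
\sum_{j\ge2}\norm{\xi_j}^2\le X^2,\qquad\sum_{j\ge2}\norm{\xi_j}\le\sqrt n\,X .
\]
The operator that defines $\xi_j$ is a tensor product of two projections, one on each side of cut $j$. It increases neither norms nor $\rank_j$. Thus $\xi_j$, like $\Omega$, is within distance $\zeta$ of a vector with $\rank_j\le r$.

We apply Lemma~\ref{lem:firstorder} to $\xi_j$, with $y=\inner{\Omega}{\psi_{j-1}}\,\trunc^j_r(\Omega)$. By \eqref{eqn:small},
\[
\norm{z_j-y}\le\frac{\norm{G_j}}{2n}+X+\zeta\le\frac32X+\zeta .
\]
Summing over $j$, and using Cauchy--Schwarz to merge the terms in $s_j$ with the bound for the first step, we obtain
\[
|\inner{\Omega}{G_1}|+\sum_{j\ge2}|\inner{\xi_j}{G_j}|
\le\sqrt8\,nX\Big(\sum_js_j^2\Big)^{1/2}+n^{3/2}\gamma X(3X+2\zeta)+n^{3/2}\sqrt\Delta\,\zeta X .
\]

\paragraph{The increments.} By \eqref{eqn:Rsmall} and $\norm{A}\le n$,
\[
\sum_j|\inner{(I-\PR_{j+2})\Omega}{A\delta_j}|\le n^{3/2}X\Big(\sum_j\norm{\delta_j}^2\Big)^{1/2}.
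\]

We add these bounds and divide by $X$. Using \eqref{eqn:sumtest}, Cauchy--Schwarz, and $8n^2+n^3\le5n^3$, we get
\[
\sqrt\eta\,\Delta X\le\sqrt{5n^3W/\mu}+3n^{3/2}\gamma X+n^{3/2}\zeta\big(2\gamma+\sqrt\Delta\big).
\]
By \eqref{eqn:gamma}, the concavity term $3n^{3/2}\gamma X$ is at most half of the left side, and $2\gamma\le\sqrt\Delta/3$. Rearranging and squaring gives
\[
\frac{\eta\Delta e}{4}\le\frac{10n^3W}{\mu}+4n^3\Delta\zeta^2,
\]
which is \eqref{eqn:goal}. \qed

\subsection{Proof of Theorem~\ref{thm:inexact}}\label{sec:proof_inexact}

Let $\rho=\eta^2\Delta/(36n^2)$, so that $2n^2\tau=\rho\eps$. We argue by induction on $k$. Suppose that \eqref{eqn:rate} holds for $k$, and consider the next sweep. It starts from a state with $e=\loss(\psi_0)\le(1-\eta)\Delta+\eps$.

Let $K_j$ be the compression of $A$ to $V_j$, let $\lambda_j=\loss(\varphi_j)$ be its lowest eigenvalue, and let $w_j=\loss(\psi_{j-1})-\lambda_j$. By \eqref{eqn:invariant}, $w_j\ge0$. If step $j$ is regular, then \eqref{eqn:tol} and $0\preceq K_j-\lambda_j\preceq nI$ give
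\begin{equation}\label{eqn:step}
\loss(\psi_j)\le\lambda_j+n\tau=\loss(\psi_{j-1})-w_j+n\tau .
\end{equation}
Since $e+n^2\tau\le(1-\eta)\Delta+2\eps\le(1-\eta/2)\Delta$, induction on $j$ shows that every step of the sweep is regular.

By the Courant--Fischer theorem, the second eigenvalue of $K_j$ is at least $\Delta$. Hence
\begin{equation}\label{eqn:localgap}
\text{at a regular step, the gap of $K_j$ is at least }\Delta-\lambda_j\ge\eta\Delta/2 .
\end{equation}
Multiplying the vectors by phases changes neither the energies nor the subspaces. We may therefore assume that $\inner{\varphi_j}{\psi_{j-1}}\ge0$ and $\inner{\psi_j}{\varphi_j}\ge0$ for all $j$.

Next we bound the terms in the sweep identity. The function $c\mapsto\norm{(K_j-c)\psi_{j-1}}$ is minimized at $c=\loss(\psi_{j-1})$, so
\[
\norm{G_j}^2\le\norm{(K_j-\lambda_j)\psi_{j-1}}^2\le nw_j .
\]
Write $u=\varphi_j-\psi_{j-1}$. Then $\inner{u}{(K_j-\lambda_j)u}=w_j$, and by \eqref{eqn:localgap},
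\[
\norm{u}^2\le2\big(1-\inner{\varphi_j}{\psi_{j-1}}^2\big)\le\frac{4w_j}{\eta\Delta}.
\]
As $\lambda_j\le\Delta$, it follows that $\inner{u}{Au}=w_j+\lambda_j\norm{u}^2\le5w_j/\eta$, and so $\norm{Au}^2\le5nw_j/\eta$. We also have $\norm{\psi_j-\varphi_j}^2\le2\tau$. Therefore
\[
\norm{A\delta_j}\le\sqrt{5nw_j/\eta}+n\sqrt{2\tau}.
\]
Let $W=\sum_jw_j$. Lemma~\ref{lem:sweep}, including its orthogonality statement, now yields
\[
\norm{(A-e)\psi_0}\le\sqrt{nW}+n\sqrt{5W/\eta}+n^2\sqrt{2\tau}\le3n\sqrt{W/\eta}+n^2\sqrt{2\tau}.
\]
On the other hand, \eqref{eqn:basic} gives $\norm{(A-e)\psi_0}^2\ge e\,\eta\Delta/2$. Thus
\[
\frac{\eta\Delta e}{2}\le\frac{18n^2W}{\eta}+4n^4\tau,
\]
and so $W\ge\rho e-n^2\tau$. Summing \eqref{eqn:step} over the sweep, we conclude that
\[
\loss(\psi_{n-1})\le e-W+n^2\tau\le(1-\rho)e+\rho\eps .
\]
This proves \eqref{eqn:rate} for $k+1$. \qed

\subsection{Proof of Theorem~\ref{thm:dmrg}}

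Since $\sigma_a(\Omega)^2\le1/a$, the area law gives
\[
\log r\cdot\sum_{a>r}\sigma_a(\Omega)^2\le S(q,\Delta)
\]
at every cut. So the stated value of $r$ satisfies Assumption~\ref{assump:rank} with $\zeta^2=\eta/100$. By Lemma~\ref{lem:tail} and \eqref{eqn:D}, the discarded weight at any regular step is at most
\[
4\cdot\frac{\eta^2\Delta\eps}{288n^4}=\tau .
\]
This is condition \eqref{eqn:tol}, and Theorem~\ref{thm:inexact} applies. \qed

\section{Discussion}\label{sec:discussion}

We have shown that two-site DMRG converges in polynomial time on gapped chains, from every state whose energy is a fixed margin below the first excited level. A safeguarded version does so with polynomial dependence on the gap and on the rank of the target. Both proofs write the full gradient as a sum of contributions from one sweep, and bound each contribution by an approximate optimality condition for its block.

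Several questions remain. Our results do not explain why DMRG often succeeds from a random or product state, whose excess energy is typically proportional to $n$. By Lemma~\ref{lem:ising}, a guarantee for every such start would need an assumption beyond the gap. The exponent $1/\theta$ in \eqref{eqn:D} is large, so Theorem~\ref{thm:dmrg} establishes polynomial complexity but does not predict the bond dimensions used in practice. We do not know whether the number of sweeps can be made independent of $n$, or whether the safeguard is really needed when the gap is small. Finally, the sweep identity uses the locality of $H$. Interactions of bounded range can be handled by grouping sites, but long-range interactions would require a different argument.

\appendix

\section{Additional proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:sweep}}

Fix $j$, and split $A=A'+A''$, where $A'=\sum_{i<j}h_i-E_0I$ and $A''=\sum_{i\ge j}h_i$. The operator $A'$ acts on the sites $1,\dots,j$, so it commutes with $\PR_{j+1}$ and $\PR_{j+2}$. By \eqref{eqn:invariant}, it follows that $(\PR_{j+2}-\PR_{j+1})A'\psi_{j-1}=0$. The operator $A''$ acts on the sites $j,\dots,n$, so it commutes with $\PL_{j-1}$, which fixes $\psi_{j-1}$. Hence the vector $(\PR_{j+2}-\PR_{j+1})A\psi_{j-1}$ is fixed by $\PL_{j-1}$, and
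\[
(\PR_{j+2}-\PR_{j+1})A\psi_{j-1}
=\PL_{j-1}(\PR_{j+2}-\PR_{j+1})\big(A-\loss(\psi_{j-1})\big)\psi_{j-1}
=(I-\PR_{j+1})G_j .
\]
Define $b_j=(I-\PR_{j+2})A\psi_j$ for $0\le j\le n-1$. The last display gives
\[
b_{j-1}=(I-\PR_{j+1})G_j+(I-\PR_{j+2})A\psi_{j-1}=(I-\PR_{j+1})G_j-(I-\PR_{j+2})A\delta_j+b_j .
\]
Since $b_{n-1}=0$, summing over $j$ yields
\[
b_0=\sum_{j=1}^{n-1}\big[(I-\PR_{j+1})G_j-(I-\PR_{j+2})A\delta_j\big].
\]
As $\PR_2\psi_0=\psi_0$ and $\PR_2\preceq\PR_3=P_1$, we also have $(A-\loss(\psi_0))\psi_0=\PR_2G_1+b_0$. This proves \eqref{eqn:identity}.

Finally, $G_1$ lies in the range of $\PR_3$, while $(I-\PR_{j+1})G_j$ lies in the range of $\PR_{j+2}-\PR_{j+1}$. For $j\ge2$ all of these ranges are mutually orthogonal. \qed

\subsection{Proof of Lemma~\ref{lem:firstorder}}

Regard all vectors as matrices across cut $j$, and let $T=z_j-\chi_j$. Then
\[
G_j=2n(\psi_{j-1}-\chi_j)-2nT .
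\]
The first term contributes at most $2ns_j\norm{\xi}$ to $|\inner{\xi}{G_j}|$.

We bound $T$ in two norms. Since $\rank_j(\psi_{j-1})\le D$, the Eckart--Young theorem gives $\norm{T}\le\norm{z_j-\psi_{j-1}}=\norm{G_j}/(2n)$. The same theorem gives
\[
\norm{z_j-y}^2\ge\sum_{a>r}\sigma_a(z_j)^2\ge(D+1-r)\,\sigma_{D+1}(z_j)^2=(D+1-r)\norm{T}_{\mathrm{op}}^2 .
\]
Let $\xi'=\trunc^j_r(\xi)$. Then $\norm{\xi-\xi'}\le\zeta$, and the nuclear norm of $\xi'$ is at most $\sqrt r\norm{\xi}$. By the duality between the nuclear and operator norms,
\[
|\inner{\xi}{T}|\le\sqrt r\norm{\xi}\norm{T}_{\mathrm{op}}+\zeta\norm{T}\le\gamma\norm{\xi}\norm{z_j-y}+\frac{\zeta\norm{G_j}}{2n}.
\]
Multiplying by $2n$ completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:test}}

We drop the index $j$, and write $\psi=\psi_{j-1}$ and $e=\loss(\psi)$. Expanding the inequality $\norm{\chi-z}^2\le\norm{\psi-z}^2$ gives $\re\inner{\chi-\psi}{G}\le-ns^2$. Since $\chi-\psi\in V_j$ and $\inner{\psi}{(A-e)\psi}=0$,
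\[
\inner{\chi}{(A-e)\chi}=2\re\inner{\chi-\psi}{G}+\inner{\chi-\psi}{(A-e)(\chi-\psi)}\le-ns^2 .
\]
The vector $G$ is orthogonal to $\psi$, and $\norm{G}\le\norm{(A-n/2)\psi}\le n/2$. So $z\ne0$, and $0<\norm{\chi}^2\le\norm{z}^2\le17/16$. The unit vector $\widehat\chi=\chi/\norm{\chi}$ therefore satisfies
\[
\loss(\widehat\chi)\le e-\tfrac{16}{17}ns^2,\qquad \norm{\widehat\chi-\psi}\le\big|1-\norm{\chi}\big|+s\le2s .
\]
As $5\mu\le5n/6\le16n/17$, this proves \eqref{eqn:test} for $\widehat\chi$. A minimizer of the proximal objective makes the left side of \eqref{eqn:test} no larger. \qed

\subsection{Proof of Lemma~\ref{lem:tail}}

Write $\varphi=\varphi_j$ and $\lambda=\loss(\varphi)\le(1-\eta/2)\Delta$. Let $\varphi=\sum_a\sigma_a\,u_a\otimes v_a$ be the Schmidt decomposition at cut $j$, keeping only the terms with $\sigma_a>0$. Since $V_j$ is a tensor product across this cut, each $u_a\otimes v_a$ lies in $V_j$. We regard $p_a=\sigma_a^2$ as a probability distribution, and use $\E$ and $\Var$ for its mean and variance. As in \eqref{eqn:localgap}, the compression of $A$ to $V_j$ has a gap of at least $\eta\Delta/2$.

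\paragraph{(Coupling between Schmidt vectors.)}
Let $M_{ab}=\inner{u_a\otimes v_a}{A(u_b\otimes v_b)}$. We claim that, for every $a$,
\begin{equation}\label{eqn:rows}
\sum_{b\ne a}|M_{ab}|\le q/2 .
\end{equation}
For $a\ne b$, any operator acting on only one side of the cut contributes nothing to $M_{ab}$. We may therefore replace $A$ by $h=h_j-I/2$, which has norm at most $1/2$. Write $h=\sum_{k,l=1}^qF_{kl}\otimes B_{kl}$, where $F_{kl}=|k\rangle\langle l|$ acts on site $j$ and $B_{kl}$ acts on site $j+1$. Then $\sum_{k,l}F_{kl}F_{kl}^*=qI$. Also $\sum_{k,l}B_{kl}B_{kl}^*$ is the partial trace of $h^2$ over site $j$, so it is at most $(q/4)I$. By the Cauchy--Schwarz and Bessel inequalities,
\[
\sum_{b\ne a}|M_{ab}|\le\sum_{b,k,l}|\inner{u_a}{F_{kl}u_b}|\,|\inner{v_a}{B_{kl}v_b}|
\le\Big(\sum_{k,l}\norm{F_{kl}^*u_a}^2\Big)^{1/2}\Big(\sum_{k,l}\norm{B_{kl}^*v_a}^2\Big)^{1/2}\le\frac q2 .
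\]

\paragraph{(Poincar\'e inequality.)}
For real numbers $f_a$, define $\varphi_f=\sum_af_a\sigma_a\,u_a\otimes v_a\in V_j$. The component of $\varphi_f$ orthogonal to $\varphi$ has squared norm $\Var(f)$. Testing the eigenvector equation for $\varphi$ against $u_a\otimes v_a$ gives $\sum_bM_{ab}\sigma_b=\lambda\sigma_a$. Together with the gap and the fact that $M$ is Hermitian, this yields
\begin{equation}\label{eqn:poincare}
\frac{\eta\Delta}{2}\Var(f)\le\inner{\varphi_f}{(A-\lambda)\varphi_f}=-\frac12\sum_{a\ne b}(f_a-f_b)^2\sigma_a\sigma_b\re M_{ab}.
\end{equation}
We choose $f_a=\sigma_a^{-\theta}$, and note that $\theta\le1/2$. Given $a$ and $b$, write $\sigma_a=me^x$ and $\sigma_b=me^{-x}$. By convexity, $|\sinh(\theta x)|\le2\theta|\sinh(x/2)|$, and so
\[
(f_a-f_b)^2\sigma_a\sigma_b=4m^{2-2\theta}\sinh^2(\theta x)\le8\theta^2m^{2-2\theta}\cosh x\le4\theta^2\big(p_af_a^2+p_bf_b^2\big).
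\]
The last step uses $p_af_a^2+p_bf_b^2=2m^{2-2\theta}\cosh((2-2\theta)x)$ and $2-2\theta\ge1$. By \eqref{eqn:rows}, the right side of \eqref{eqn:poincare} is at most $2q\theta^2\,\E f^2$. With our value of $\theta$, this gives
\begin{equation}\label{eqn:var}
\Var(f)\le\frac{\eta}{16}\,\E f^2 .
\end{equation}

\paragraph{(Weight on large coefficients.)}
Let $\sigma_*=\sqrt{\eta/r}/10$. Split $\varphi=\varphi'+\varphi''$, where $\varphi'$ contains the Schmidt terms with $\sigma_a\ge\sigma_*$. The matrix $\varphi''$ has operator norm at most $\sigma_*$, while $\trunc^j_r(\Omega)$ has nuclear norm at most $\sqrt r$. By \eqref{eqn:basic},
\[
\sqrt{\eta/2}\le|\inner{\Omega}{\varphi}|\le\zeta+\norm{\varphi'}+\sqrt r\,\sigma_*\le\norm{\varphi'}+\sqrt\eta/5 .
\]
Hence $\norm{\varphi'}^2\ge\eta/4$. In other words, $f\le\sigma_*^{-\theta}$ with probability at least $\eta/4$.

\paragraph{(Tail bound.)}
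Let $Y=\max\{f-\sigma_*^{-\theta},0\}$. It vanishes with probability at least $\eta/4$, so Cauchy--Schwarz gives $(\E Y)^2\le(1-\eta/4)\E Y^2$. Since $Y$ is a $1$-Lipschitz function of $f$,
\[
\frac\eta4\,\E Y^2\le\Var(Y)\le\Var(f).
\]
By \eqref{eqn:var}, $\E Y^2\le\E f^2/4$. Therefore $(\E f^2)^{1/2}\le\sigma_*^{-\theta}+\frac12(\E f^2)^{1/2}$, which means that
\[
\sum_a\sigma_a^{2-2\theta}=\E f^2\le4\sigma_*^{-2\theta}.
\]
Finally, $\sigma_a^2\le1/D$ for $a>D$, so
\[
\sum_{a>D}\sigma_a^2\le D^{-\theta}\sum_a\sigma_a^{2-2\theta}\le4\big(D\sigma_*^2\big)^{-\theta}=4\Big(\frac{100\,r}{\eta D}\Big)^\theta,
\]
as claimed. \qed

\section{Proofs for examples (Section~\ref{sec:examples})}\label{app:examples}

\subsection{Proof of Corollary~\ref{cor:path}}

Let $\rho=\Delta/(480n^2)$. Theorem~\ref{thm:dmrg} in case (a), and Theorem~\ref{thm:safe} in case (b), show the following for each $H(t)$: from any state of loss at most $\Delta/2$, running $k$ sweeps gives loss at most $e^{-\rho k}\Delta/2+\eps$. For $k\ge2/\rho$, this is at most $\Delta/4$.

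Consecutive Hamiltonians differ by at most $n\Lambda/N\le\Delta/8$ in operator norm. Passing to the next stage therefore changes both the energy of the current state and the ground energy by at most $\Delta/8$, so it raises the loss by at most $\Delta/4$. The initial state has loss zero for $H(0)$. By induction, every stage starts with loss at most $\Delta/2$ and ends with loss at most $\Delta/4$. The additional sweeps on $H(1)$ reduce the loss to at most $\eps\Delta/2+\eps\le2\eps$. \qed

\subsection{Proof of Lemma~\ref{lem:ising}}

The Hamiltonian is diagonal in the basis of binary strings. The string $0\cdots0$ has energy $0$, and the string $1\cdots1$ has energy $\Delta$. Every other string contains two unequal neighbors, so its energy is at least $1$. This proves the claims about the spectrum.

At the state $|1\cdots1\rangle$, the space $V_j$ is spanned by the strings that equal $1$ outside the sites $j$ and $j+1$. Since $n\ge3$, the string $0\cdots0$ is not among them. Thus $|1\cdots1\rangle$ is, up to a phase, the unique minimizer of the energy over unit vectors in $V_j$. It has rank one, so the update \eqref{eqn:dmrg} returns it. Any update that satisfies \eqref{eqn:test} cannot increase the energy, and so must return it as well. \qed

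\end{document}
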